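# Flags versus Faces: A 4/3-Power Bound for Convex Polytopes via an Entropic Upper Bound Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

The number of faces and the number of complete flags are the two standard measures of the size of a convex polytope. Bárány asked whether, in each fixed dimension, the second is at most a constant multiple of the first. The Upper Bound Theorem gives only a polynomial relation whose exponent grows with the dimension. We prove that every $d$-polytope has at most $C_d f^{4/3}$ complete flags, where $f$ is its number of $\lfloor d/2\rfloor$-dimensional faces. The main tool is an entropic Upper Bound Theorem: up to a logarithmic term, the entropy of the facet in a uniformly random flag is at most $d/2$ times its mutual information with the vertex. From it we derive lower bounds on the entropy of every face in a random flag, and we show that their leading coefficients are optimal in every even dimension. As an application, every pulling triangulation of a polytope with $N$ faces has $O_d(N^{4/3})$ simplices. We do not reach the exponent one that Bárány asked for.

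## 1 Introduction

In the combinatorics of convex polytopes, size is measured in two ways. One can count the nonempty faces of a $d$-polytope $P$, obtaining a number $N(P)$. One can also count its complete flags, that is, the chains with one face in each dimension, obtaining a number $\Phi(P)$. The first quantity governs algorithms that list the faces, while the second bounds the size of standard triangulations (Avis et al., 1997). Flags also control metric quantities such as the Mahler volume (Winter, 2026).

Every face belongs to a flag, so $N(P)\le (d+1)\Phi(P)$. Bárány asked whether the converse inequality
$$
\Phi(P)\le C_d\,N(P) \tag{1}
$$
holds. The question is discussed in the recent preprint *Flags, faces and Kalai's $3^d$ conjecture* (2026), which connects a weakened form of (1) with face numbers of centrally symmetric polytopes. Inequality (1) is immediate for simple and for simplicial polytopes. It also holds for $d\le4$, because vertex figures of 4-polytopes have planar graphs; see Eppstein et al. (2003) for flag numbers in that dimension.

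In higher dimensions a face may contain many faces and also lie in many faces, and the difficulty is to limit how often both happen. The Upper Bound Theorem of McMullen (1970), extended to flag numbers by Billera and Ehrenborg (2000), gives $\Phi(P)=O_d(N(P)^{\lfloor d/2\rfloor})$. We know of no published bound whose exponent is independent of $d$.

We prove such a bound, with an exponent below $4/3$ and using only the faces of middle dimension.

**Theorem 1.** *Let $d\ge2$, $q=\lfloor d/2\rfloor$ and*
$$
\alpha_d=\frac{4q-2}{3q-1}<\frac43 .
$$
*If $P$ is a convex $d$-polytope with $f_q$ faces of dimension $q$, then*
$$
\Phi(P)\le C_d\,f_q^{\alpha_d}(\log f_q)^{C_d}.
$$
*In particular, $\Phi(P)\le C_d\,f_q^{4/3}\le C_d\,N(P)^{4/3}$.*

The proof has two ingredients. First, we replace the number of vertices in the Upper Bound Theorem by the information that a random vertex carries about a facet containing it. Second, we apply this inequality in nested intervals of the face lattice. This shows that the middle face of a random flag retains about three quarters of the entropy of the whole flag, or more.

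Section 2 introduces random flags and greedy bases and states the entropic Upper Bound Theorem. Section 3 derives the entropy bounds behind Theorem 1. Section 4 tests their sharpness on two families of examples, and Section 5 applies them to triangulations. Section 6 describes what remains open. Proofs are collected in Section A.1 of the supplementary material.

**Notation**: We write $f_k$ for the number of $k$-dimensional faces and $\operatorname{aff}$ for the affine hull. The empty set is a face of dimension $-1$. Logarithms are natural. The symbols $H$, $I$ and $D(\cdot\|\cdot)$ denote Shannon entropy, mutual information and relative entropy. A constant $C_d$ depends only on its subscript and may change from one occurrence to the next.

## 2 Method

### 2.1 Random flags

Let
$$
X=(\emptyset=X_{-1}\subset X_0\subset\dots\subset X_{d-1}\subset X_d=P),\qquad \dim X_i=i,
$$
be a uniformly random complete flag of $P$. Then
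$$
H(X)=\log\Phi(P),\qquad H(X_k)\le\log f_k. \tag{2}
$$
An upper bound on flags therefore follows from a lower bound on the entropy of a single face.

We use three standard properties of face lattices (Ziegler, 1995, Theorem 2.7). The interval between an $i$-face and an $l$-face containing it is the face lattice of a polytope of dimension $l-i-1$. The reversed lattice is the face lattice of the polar polytope. An interval with $l-i=2$ has exactly two interior elements.

The first property and the uniformity of $X$ give a *Markov property*. Given all $X_j$ with $j\le i$ or $j\ge l$, the remaining faces form a uniformly random flag of the polytope $[X_i,X_l]$. In that polytope, $X_{i+1}$ is the vertex and $X_{l-1}$ is the facet.

The third property prevents the vertex of a random flag from concentrating on a small affine subspace.

**Proposition 2.** *Let $G$ be a polytope of dimension $s-1\ge1$, and let $\nu_G$ be the law of the vertex in a uniformly random flag of $G$. Every affine subspace $A$ of dimension $j-1$ satisfies $\nu_G(A)\le j/s$.*

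### 2.2 Greedy bases

Let $Q$ be an $s$-polytope whose vertices are linearly ordered. The *greedy basis* $B(G)$ of a facet $G$ consists of those vertices of $G$ that do not lie in the affine hull of the earlier vertices of $G$. It has $s$ elements and spans $\operatorname{aff}G$, so it determines $G$.

For simplicial polytopes, each facet splits into two parts either of which determines it. This observation goes back to McMullen (1970) and underlies the short proof of the asymptotic Upper Bound Theorem by Seidel (1995). Pushing the vertices, a classical perturbation (Lee, 1991), transfers it to greedy bases.

**Proposition 3.** *Let $Q$ be an $s$-polytope, $s\ge2$, with linearly ordered vertices. There are partitions*
$$
B(G)=B^-(G)\sqcup B^+(G),
$$
*one for each facet $G$, such that both maps $G\mapsto B^-(G)$ and $G\mapsto B^+(G)$ are injective.*

One of the two parts may be empty.

### 2.3 An entropic Upper Bound Theorem

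We apply Proposition 3 to the order in which vertices first appear in an independent random sample. A facet can be described by the sample positions of its greedy basis. Proposition 2 implies that these positions cost about $s$ times the mutual information between vertex and facet. Proposition 3 allows us to report only the cheaper part, which halves the cost.

**Proposition 4.** *Let $V$ and $F$ be the vertex and the facet in a uniformly random flag of an $s$-polytope, $s\ge2$. Then*
$$
H(F)\le\frac s2\,I(V;F)+C_s\log\{2+I(V;F)\}. \tag{3}
$$

Combining random samples with the Upper Bound Theorem is an idea of Clarkson and Shor (1989). Describing an object by positions in a shared sample, at a cost given by mutual information, is familiar from Harsha et al. (2010) and Li and El Gamal (2018).

We always have $I(V;F)\le\log f_0$. When facets have many vertices, $I(V;F)$ can be much smaller, and this gain is what we use below.

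## 3 Entropy estimates

Throughout this section, $X$ is a uniformly random flag of the $d$-polytope $P$, and
$$
L=\log\{2+\log\Phi(P)\}.
$$

### 3.1 What one face reveals about another

Inequality (3) says that the vertex removes at least a fraction $2/s$ of the uncertainty about the facet, up to a small error. After the vertex is revealed, the same statement applies in its vertex figure, and we can continue upward. For integers $a\ge1$ and $b\ge2$, define
$$
\theta(a,b)=\prod_{s=b}^{a+b-1}\Big(1-\frac2s\Big)=\frac{(b-1)(b-2)}{(a+b-1)(a+b-2)}. \tag{4}
$$

**Proposition 5.** *Let $-1\le i<k<l\le d$, and put $a=k-i$ and $b=l-k$. If $b\ge2$, then*
$$
H(X_{l-1}\mid X_k,X_l)\le\theta(a,b)\,H(X_{l-1}\mid X_i,X_l)+C_dL. \tag{5}
$$
*If $a\ge2$, then*
$$
H(X_{i+1}\mid X_i,X_k)\le\theta(b,a)\,H(X_{i+1}\mid X_i,X_l)+C_dL. \tag{6}
$$

### 3.2 Choosing the order of exposure

The factor $\theta(a,b)$ is below $1/4$ whenever $b\le a+1$. We therefore expose the flag from both ends toward $X_k$, always advancing on the longer side. Proposition 5 bounds the share of each newly exposed entropy that remains when $X_k$ is known. Summing over the steps gives the following result.

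**Theorem 6.** *Let $d\ge2$ and $q=\lfloor d/2\rfloor$. Then*
$$
H(X_q)\ge\frac{3q-1}{4q-2}\log\Phi(P)-C_dL. \tag{7}
$$
*Moreover, for every integer $k$ with $0\le k\le d/2-1$,*
$$
\min\{H(X_k),H(X_{d-1-k})\}\ge\gamma_{d,k}\log\Phi(P)-C_dL, \tag{8}
$$
*where*
$$
\gamma_{d,k}=1-\frac{(d-k-1)(d-k-2)}{d(d-1)}.
$$

Theorem 1 follows from (2) and (7). In the same way, (8) bounds $\Phi(P)$ by $f_k^{1/\gamma_{d,k}}$ up to logarithmic factors. For vertices the exponent is $d/2$, as in the Upper Bound Theorem for even $d$. For edges it is about $d/4$, and it falls below $4/3$ at the middle dimension.

## 4 Examples

We consider two families. The first shows that the entropy bounds are sharp. The second shows that they fail for general graded lattices.

For the first family, let $d=2q$ and let $P$ be the cyclic $d$-polytope with $n$ vertices, where $n\to\infty$. By Gale's evenness condition (Ziegler, 1995, Theorem 0.7), its facets are the unions of $q$ disjoint pairs of cyclically consecutive vertices. Hence $\log\Phi(P)=q\log n+O_d(1)$.

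A uniform flag is a uniform facet together with a uniform ordering of its $d$ vertices. The face $X_k$ consists of the first $k+1$ of them, so it misses a given pair with probability $1-\gamma_{d,k}$. If $X_k$ meets exactly $j$ pairs, there are at most $(3n)^j$ possibilities for it. The expected value of $j$ is $q\gamma_{d,k}$, and therefore
$$
H(X_k)\le\log(q+1)+q\gamma_{d,k}\log(3n)=\gamma_{d,k}\log\Phi(P)+O_d(1).
$$
Thus, for even $d$, no coefficient in (8) can be increased. Since $\gamma_{2q,q-1}=(3q-1)/(4q-2)$, the polars of cyclic polytopes show the same for (7). Cyclic polytopes also have $H(F)=q\log n+O_d(1)$ and $I(V;F)=\log n+O_d(1)$, so the coefficient in (3) is optimal for even $s$.

For the second family, take the lattice of subspaces of $\mathbb F_p^{d+1}$, where $p\to\infty$. It has the same rank as the face lattice of a $d$-polytope. Its number of maximal chains is of order $p^{d(d+1)/2}$, and its number of elements is of order $p^{\lfloor(d+1)^2/4\rfloor}$. The exponent relating them is $2-1/(q+1)\ge3/2$.

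Random flags of subspaces have the Markov property and satisfy the analogue of Proposition 2. However, a random hyperplane has entropy about $d\log p$, while its mutual information with a point on it is about $\log p$. These lattices lack the factor $1/2$ in (3), which convexity supplies through Proposition 3.

## 5 Application

Convex hull algorithms commonly handle degenerate input either by constructing the face lattice or by triangulating. Avis et al. (1997) showed that both objects can be much larger than the combined list of vertices and facets. Theorem 1 allows us to compare the two objects with each other.

Fix a linear order on the vertices of $P$, and let $v(G)$ be the first vertex of a nonempty face $G$. The associated *pulling triangulation* (Lee, 1991) consists of the $d$-simplices
$$
\operatorname{conv}\{v(G_0),\dots,v(G_d)\}
$$
and their faces. Here $G_0\subset\dots\subset G_d=P$ ranges over the complete flags with $v(G_j)\notin G_{j-1}$ for $j=1,\dots,d$.

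**Corollary 7.** *Let $P$ be a $d$-polytope, $d\ge2$, and let $q=\lfloor d/2\rfloor$. Each of the following numbers is at most $C_df_q^{4/3}$:*

1. *the number of simplices in any pulling triangulation of $P$;*
2. *the number of simplices in the barycentric subdivision of $P$;*
3. *the number of pairs of faces $G\subset G'$.*

In fixed dimension, passing from the faces to a pulling triangulation thus multiplies the size by at most $O_d(N(P)^{1/3})$, however degenerate the polytope is.

## 6 Discussion

We have shown that the number of flags of a convex polytope is at most a constant times the $4/3$ power of its number of middle-dimensional faces. The bound follows from entropy inequalities whose leading coefficients are optimal in every even dimension.

The result has three limitations. Firstly, it does not decide Bárány's linear inequality (1). Section 4 shows that the entropy of the middle face in a uniform flag cannot yield a better exponent in even dimension. Cyclic polytopes do satisfy (1), but their most numerous middle faces, which meet every consecutive pair of a facet, occur in only a fraction of the flags. A proof of (1) along these lines would have to favor such faces.

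Secondly, we have not tracked the dependence of the constants on $d$. Theorem 1 concerns fixed dimension, and we claim no consequence for Kalai's $3^d$ conjecture.

Lastly, Proposition 3 uses a convex realization of each interval of the face lattice. We do not know whether Theorem 1 holds for regular cell decompositions of spheres whose face posets are lattices.

## A Supplementary material

### A.1 Proofs

**Proof of Proposition 2.** For $0\le i\le s-2$, let $\rho_i$ act on the flags of $G$ by replacing the $i$-face with the only other face between its two neighbors. Each $\rho_i$ is an involution, so it preserves the uniform distribution.

Let $X$ be a uniform flag of $G$, with $X_{s-1}=G$. Put $u_0=X_0$. For $1\le j\le s-1$, let $u_j$ be the vertex of the flag
$$
Y=\rho_0\rho_1\cdots\rho_{j-1}X,
$$
where $\rho_{j-1}$ is applied first. Every $u_j$ has law $\nu_G$.

We have $Y_j=X_j$. For $0\le i<j$, the faces $X_i$ and $Y_i$ are distinct facets of $Y_{i+1}$, so any face containing both contains $Y_{i+1}$. Since $X_i\subseteq X_{j-1}$, the inclusion $Y_i\subseteq X_{j-1}$ would imply $Y_{i+1}\subseteq X_{j-1}$. Starting from $Y_j\not\subseteq X_{j-1}$, downward induction gives $u_j\in X_j\setminus X_{j-1}$.

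Because $X_{j-1}=G\cap\operatorname{aff}X_{j-1}$, the points $u_0,\dots,u_{s-1}$ are affinely independent. An affine subspace $A$ of dimension $j-1$ contains at most $j$ of them. Taking expectations gives $s\,\nu_G(A)\le j$. ∎

**Proof of Proposition 3.** Place $Q$ in $\mathbb R^s$ with the origin in its interior, and list its vertices in order as $v_1,\dots,v_n$. For small $t>0$, set
$$
\varepsilon_i=t^{\,n+1-i},\qquad v_i'=\frac{v_i}{1+\varepsilon_i}.
$$
Thus $\varepsilon_i=o(\varepsilon_j)$ as $t\to0$ whenever $i<j$.

Fix a facet $G$, and identify $B=B(G)$ with its set of indices. The vectors $v_i$, $i\in B$, form a linear basis of $\mathbb R^s$. Let $\ell_t$ be the linear functional with $\ell_t(v_i')=1$ for all $i\in B$. We claim that, for small $t$,
$$
\ell_t(v_j')<1\qquad\text{for all }j\notin B. \tag{A.1}
$$
As $t\to0$, $\ell_t$ converges to the functional that equals one on $G$. This proves (A.1) when $v_j\notin G$. If $v_j\in G$ and $j\notin B$, the definition of the greedy basis gives an affine combination $v_j=\sum_{i\in B,\,i<j}\lambda_iv_i$. Hence
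$$
\ell_t(v_j)=1+\sum_{i\in B,\,i<j}\lambda_i\varepsilon_i<1+\varepsilon_j
$$
for small $t$, which is (A.1).

Choose $t$ so that (A.1) holds for all facets at once. Then move the points $v_i'$ slightly into general position. Linear independence and the strict inequalities persist. The convex hull is a simplicial polytope $Q'$ with the origin in its interior, and every $B(G)$ is the vertex set of a facet of $Q'$.

The polar of $Q'$ is simple. For a subset $R$ of a facet of $Q'$, let $R^\diamond$ be the corresponding face of the polar, with $\emptyset^\diamond$ the whole polar. The vertex $B^\diamond$ lies on the $s$ edges $(B\setminus\{i\})^\diamond$, $i\in B$. For $R\subseteq B$, such an edge belongs to $R^\diamond$ exactly when $i\notin R$.

Choose a linear functional taking distinct values on the vertices of the polar. Let $B^-$ consist of those $i\in B$ whose edge descends from $B^\diamond$, and let $B^+=B\setminus B^-$. All edges of $(B^-)^\diamond$ at $B^\diamond$ ascend, so $B^\diamond$ is the unique lowest vertex of $(B^-)^\diamond$. Likewise, it is the unique highest vertex of $(B^+)^\diamond$. Each of $B^-$ and $B^+$ therefore determines $B$, and $B$ determines $G$. ∎

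**Proof of Proposition 4.** Let $\nu$ be the law of $V$. It gives positive mass to every vertex. Given $F=G$, the law of $V$ is the measure $\nu_G$ of Proposition 2, so
$$
I:=I(V;F)=\mathbb E\,D(\nu_F\|\nu).
$$
Let $W=(W_1,W_2,\dots)$ be an i.i.d. sample from $\nu$, independent of the flag. Almost surely every vertex appears, and we order the vertices by first appearance.

*Step 1: positions of a greedy basis.* Fix a facet $G$ and put $A_0=\emptyset$. For $j=1,\dots,s$, define
$$
K_j=\min\{n:W_n\in G\setminus A_{j-1}\},\qquad A_j=\operatorname{aff}\{W_{K_1},\dots,W_{K_j}\}.
$$
Then $K_1<\dots<K_s$ and $B(G)=\{W_{K_1},\dots,W_{K_s}\}$. Set
$$
p_j=\nu(G\setminus A_{j-1}),\qquad r_j=\nu_G(A_j\setminus A_{j-1}).
$$
The $p_j$ are positive and nonincreasing, and the $r_j$ sum to one.

In an i.i.d. sequence, the waiting time to enter a set is independent of the point at which the set is entered. Hence, given $W_{K_1},\dots,W_{K_s}$, the increment $K_j-K_{j-1}$ is geometric with mean $1/p_j$, where $K_0=0$. The conditional mean of $K_j$ is thus at most $s/p_j$. Jensen's inequality gives
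$$
\mathbb E(\log K_j\mid W_{K_1},\dots,W_{K_s})\le\log s+\log(1/p_j). \tag{A.2}
$$

The sets $A_j\setminus A_{j-1}$ partition the vertices of $G$, and the $j$th part has $\nu$-mass at most $p_j$. By the log-sum inequality,
$$
D(\nu_G\|\nu)\ge\sum_{j=1}^sr_j\log\frac{r_j}{p_j}\ge\sum_{j=1}^sr_j\log\frac1{p_j}-\log s.
$$
Proposition 2 gives $r_1+\dots+r_j\le j/s$ for each $j$. Since $\log(1/p_j)$ is nondecreasing, summation by parts yields
$$
\sum_{j=1}^sr_j\log\frac1{p_j}\ge\frac1s\sum_{j=1}^s\log\frac1{p_j}.
$$
These inequalities hold for every realization of the $A_j$. We combine them with (A.2) and average over $G=F$. From now on $K_j$ refers to the random facet $F$, and we obtain
$$
\sum_{j=1}^s\mathbb E\log K_j\le sI+2s\log s. \tag{A.3}
$$

*Step 2: reporting the cheaper part.* For each ordering of the vertices, fix partitions as in Proposition 3. The partition of $B(F)$ splits $\{1,\dots,s\}$ into two index sets. Let $J$ be the one with the smaller sum of $\log K_j$, and let $\sigma\in\{-,+\}$ record which part it is, with ties resolved in favor of $-$. Put $M_j=K_j$ for $j\in J$ and $M_j=1$ otherwise. By (A.3),
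$$
\sum_{j=1}^s\mathbb E\log M_j\le\mu:=\frac s2I+s\log s. \tag{A.4}
$$

Given $W$, the data $(\sigma,J,M_1,\dots,M_s)$ determine $B^\sigma(F)$, and hence determine $F$. Since $F$ is independent of $W$,
$$
H(F)=H(F\mid W)\le(s+1)\log2+\sum_{j=1}^sH(M_j). \tag{A.5}
$$

*Step 3: from logarithms to entropy.* A positive integer-valued variable $M$ with $m=\mathbb E\log M<\infty$ satisfies
$$
H(M)\le m+1+\log(1+m). \tag{A.6}
$$
This is clear if $m=0$. Otherwise, put $\beta=1+1/m$ and compare the law of $M$ with the law proportional to $n^{-\beta}$. Nonnegativity of relative entropy gives $H(M)\le\beta m+\log\sum_{n\ge1}n^{-\beta}$, and the sum is at most $1+m$.

Combining (A.4), (A.5) and (A.6), we get
$$
H(F)\le\mu+s+s\log(1+\mu)+(s+1)\log2,
$$
which implies (3). ∎

**Proof of Proposition 5.** Suppose $b\ge2$. Fix $j$ with $i\le j<k$ and put $s=l-j-1$, so that $s\ge b\ge2$. Given $X_j$ and $X_l$, the faces between them form a uniform flag of an $s$-polytope, with vertex $X_{j+1}$ and facet $X_{l-1}$. This polytope has at most $\Phi(P)$ flags, so the error term in (3) is at most $C_dL$. Averaging (3) over $X_j$ and $X_l$ gives
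$$
H(X_{l-1}\mid X_j,X_l)\le\frac s2\,I(X_{j+1};X_{l-1}\mid X_j,X_l)+C_dL.
$$
By the Markov property,
$$
I(X_{j+1};X_{l-1}\mid X_j,X_l)=H(X_{l-1}\mid X_j,X_l)-H(X_{l-1}\mid X_{j+1},X_l).
$$
Therefore
$$
H(X_{l-1}\mid X_{j+1},X_l)\le\Big(1-\frac2s\Big)H(X_{l-1}\mid X_j,X_l)+C_dL.
$$

We apply this for $j=i,\dots,k-1$, so that $s$ runs from $a+b-1$ down to $b$. All factors lie in $[0,1]$ and their product is $\theta(a,b)$. There are at most $d$ error terms, which proves (5). Applying (5) to the polar polytope proves (6). ∎

**Proof of Theorem 6.** Fix $k$ with $0\le k\le d-1$. We start from $(i,l)=(-1,d)$ and write $a=k-i$ and $b=l-k$ for the current values. While $\max\{a,b\}\ge2$, we perform one of two steps:

- if $b\ge a$, expose $X_{l-1}$ and decrease $l$ by one;
- if $a>b$, expose $X_{i+1}$ and increase $i$ by one.

Both $a$ and $b$ remain at least one. The procedure ends at $a=b=1$, when every face other than $X_k$ has been exposed.

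Let $Z_1,\dots,Z_{d-1}$ be the faces in their order of exposure, and put
$$
h_t=H(Z_t\mid Z_1,\dots,Z_{t-1}),\qquad h_t'=H(Z_t\mid Z_1,\dots,Z_{t-1},X_k).
$$
The chain rule gives
$$
\sum_th_t\le\log\Phi(P),\qquad\sum_th_t'=\log\Phi(P)-H(X_k). \tag{A.7}
$$

Let $(i,l)$ be the current pair just before step $t$. By the Markov property, $h_t=H(Z_t\mid X_i,X_l)$. Conditioning reduces entropy, so $h_t'$ is at most the left side of (5) or of (6), according to the type of step. Writing $a_t=\min\{a,b\}$ and $b_t=\max\{a,b\}$, Proposition 5 gives
$$
h_t'\le\theta(a_t,b_t)\,h_t+C_dL.
$$
With $\theta^*=\max_t\theta(a_t,b_t)$, it follows from (A.7) that
$$
H(X_k)\ge(1-\theta^*)\log\Phi(P)-C_dL. \tag{A.8}
$$

It remains to bound $\theta^*$. By (4), $\theta(a,b)$ is nondecreasing in $b$ and nonincreasing in $a$. In addition,
$$
\theta(a,a+1)=\frac{a-1}{4a-2}
$$
is increasing in $a$. Once $a$ and $b$ differ by at most one, they do so for the rest of the procedure.

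For $k=q$, the initial pair $(a_1,b_1)$ is $(q,q+1)$ if $d$ is even and $(q+1,q+1)$ if $d$ is odd. At every step we have $b_t\le q+1$ and $a_t\ge b_t-1$. Hence
$$
\theta(a_t,b_t)\le\theta(b_t-1,b_t)\le\theta(q,q+1)=\frac{q-1}{4q-2},
$$
and (A.8) gives (7).

For $k\le d/2-1$, the initial pair is $(k+1,d-k)$, with $d-k\ge k+2$. At every step, either $a_t=k+1$ and $b_t\le d-k$, or $a_t\le k$ and $b_t\le a_t+1$. In the second case $\theta(a_t,b_t)\le\theta(k+1,k+2)$. In both cases, therefore,
$$
\theta(a_t,b_t)\le\theta(k+1,d-k)=1-\gamma_{d,k}.
$$
This proves (8) for $X_k$. The bound for $X_{d-1-k}$ follows by polarity. ∎

**Proof of Theorem 1.** Write $T=\log\Phi(P)$. By (2) and (7),
$$
T\le\alpha_d\log f_q+C_d\log(2+T). \tag{A.9}
$$
The last term is at most $T/2$ plus a constant depending only on $d$. Since $f_q\ge3$, this gives $T\le C_d\log f_q$. Substituting into the last term of (A.9), we obtain
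$$
T\le\alpha_d\log f_q+C_d\log\log f_q+C_d,
$$
which is the first assertion. As $\alpha_d<4/3$, the logarithmic factor is at most $C_df_q^{4/3-\alpha_d}$, and the second assertion follows. ∎

**Proof of Corollary 7.** A pulling triangulation has at most $\Phi(P)$ simplices of dimension $d$, and the barycentric subdivision has exactly $\Phi(P)$. Each such simplex has $2^{d+1}$ faces. Every pair $G\subset G'$ extends to a complete flag, and each flag contains at most $(d+2)^2$ such pairs. All three numbers are therefore at most $C_d\Phi(P)$, and Theorem 1 applies. ∎
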